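\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\bff}{\mathbf f}
\newcommand{\bY}{\mathbf Y}
\newcommand{\TV}{\mathsf{TV}}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cov}{cov}

\title{The price of a warm start: optimal dimension dependence\\ for log-concave sampling without strong convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A smooth log-concave distribution on $\R^d$ with bounded condition number can be sampled with $d^{o(1)}$ first-order queries if it is strongly log-concave, or if the algorithm is handed a warm start. We determine the dimension dependence when neither is assumed. When the condition number is measured by the Poincar\'e constant or the covariance, and the algorithm is given the mode, the complexity is $\widetilde\Theta(d^{1/2})$.

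The upper bound holds to high accuracy and improves on $d^{1+o(1)}$. The lower bound holds for all randomized algorithms, and shows that finding a warm start is polynomially harder than using one.

The algorithm fixes one Brownian path, closes the Langevin equation into a loop, and solves for the whole loop by Nesterov acceleration. Its analysis rests on two pathwise estimates for the Langevin diffusion that hold simultaneously for all translates of the path and need no higher-order smoothness.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the number of evaluations of $f$ and $\nabla f$ needed to draw a sample from $\pi\propto\exp(-f)$ on $\R^d$, where $f$ is convex and $\beta$-smooth and a minimizer of $f$ is known.

Suppose first that $f$ is $\alpha$-strongly convex, and put $\kappa=\beta/\alpha$. Altschuler and Chewi~\cite{AC}, and independently Fan, Yuan and Chen~\cite{FYC}, gave high-accuracy samplers with complexity $\widetilde O(\kappa d^{1/2})$. The main point of~\cite{AC} is that a \emph{warm start}, meaning a law at constant R\'enyi divergence from $\pi$, can be computed as cheaply as it can be used. The exponent $1/2$ has since fallen all the way to zero~\cite{Ope,Guo}.

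Strong convexity, however, is a narrow notion of good conditioning. It fails for every target with exponential tails, even for a product of logistic distributions. The quantity that controls mixing from a warm start is the Poincar\'e constant, the least $C_{\mathsf{PI}}$ such that $\operatorname{var}_\pi\varphi\le C_{\mathsf{PI}}\,\E_\pi|\nabla\varphi|^2$ for all $\varphi$. For log-concave $\pi$ it equals $\|\cov\pi\|_{\rm op}$ up to a factor $O(\log d)$~\cite{Kla}. We therefore consider the larger class
\[
\mathcal C(d,\kappa)=\bigl\{\pi\propto\exp(-f)\;:\;f\in C^2(\R^d),\ \ 0\preceq\nabla^2f\preceq\beta I,\ \ \beta\,C_{\mathsf{PI}}(\pi)\le\kappa\bigr\}.
\]
The algorithm is told $\beta$, $\kappa$ and a minimizer of $f$.

\paragraph*{The gap between cold and warm starts.}
From a warm start, targets in this class can still be sampled with $d^{o(1)}$ queries when $\kappa$ is bounded~\cite{Guo}. From the mode, the initial R\'enyi divergence is $\widetilde O(d)$, and a Poincar\'e inequality only guarantees an additive decrease per step. The best bound we know of is the resulting $d^{1+o(1)}$. So nearly all of the cost lies in reaching a warm start, and we ask:
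\begin{center}
\emph{What is the query complexity of a warm start for a smooth log-concave distribution?}
\end{center}

\subsection{Contributions}

We show that the answer is $\widetilde\Theta(d^{1/2})$ for bounded $\kappa$; see Table~\ref{tab}.

\paragraph*{Result 1: Faster high-accuracy sampling from the mode.}

\begin{theorem}[Informal version of Theorem~\ref{thm:upper}]
Every $\pi\in\mathcal C(d,\kappa)$ can be sampled to total variation error $\eps$ with $d^{1/2}\,(\kappa\log(d/\eps))^{O(1)}$ first-order queries.
\end{theorem}

\paragraph*{Result 2: The dimension dependence is optimal.}

\begin{theorem}[Informal version of Theorem~\ref{thm:lower}]
For all $\kappa$ above an absolute constant, sampling from $\mathcal C(d,\kappa)$ to total variation error $1/2$ requires $\Omega(\min\{\sqrt{\kappa d},\,d\})$ first-order queries.
\end{theorem}

Thus the subpolynomial complexity of~\cite{Ope} does not extend from strongly log-concave to well-conditioned log-concave targets. Altschuler and Chewi asked whether warm starts are essential~\cite[\S6]{AC}. For this class they are: a warm start changes the optimal dimension exponent from $1/2$ to $0$.

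The two results match up to logarithms when $\kappa$ is polylogarithmic, and in the exponent of $d$ when $\kappa=d^{o(1)}$. They do not match in $\kappa$. The power of $\kappa$ in our upper bound is a large absolute constant, which we have not optimized.

\begin{table}[h]
\centering
\begin{tabular}{llll}
\textbf{Target} & \textbf{Start} & \textbf{Queries} & \textbf{Reference}\\
strongly log-concave & mode & $d^{o(1)}$ & \cite{Ope,Guo}\\
$\mathcal C(d,\kappa)$ & warm & $d^{o(1)}$ & \cite{Guo}\\
$\mathcal C(d,\kappa)$ & mode & $\widetilde O(d^{2})$ & \cite{CCSW}\\
$\mathcal C(d,\kappa)$ & mode & $\widetilde O(d^{3/2})$ & \cite{AC,FYC}\\
$\mathcal C(d,\kappa)$ & mode & $d^{1+o(1)}$ & \cite{CCSW} with \cite{Guo}\\
$\mathcal C(d,\kappa)$ & mode & $\widetilde O(d^{1/2})$ and $\Omega(d^{1/2})$ & Theorems~\ref{thm:upper} and~\ref{thm:lower}
\end{tabular}
\caption{\small Dimension dependence for constant $\kappa$ and constant accuracy.}\label{tab}
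\end{table}

\subsection{Challenges and techniques}

\paragraph*{Why is the mode a bad start?}
Without strong convexity, the bulk of $\pi$ can lie at distance of order $d$ from the mode, and the force pulling toward it can have constant size. An overdamped chain then needs time $d$ to arrive. Our lower bound places a hard linear system along this journey. This suggests that a fast algorithm should use momentum.

\paragraph*{Accelerating a loop.}
Momentum is hard to combine with sampling, because a chain with little friction accumulates its discretization errors. We keep the two apart. We draw a single Brownian path on a short interval $[0,T]$ and look for a solution of the Langevin equation that ends where it began. Such a loop is close to a stationary trajectory. The loop equation is the sum of a smooth convex gradient and a known monotone affine map, so Nesterov acceleration applies to it. The noise is frozen, and the optimizer sees a deterministic problem.

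To halve the distance $D$ to the loop, we use about $\sqrt D$ accelerated iterations on a grid of about $\sqrt{d/D}$ time points. Every halving thus costs about $\sqrt d$ queries.

\paragraph*{Two uniform estimates.}
The optimizer sees the Brownian path and can adapt to it, so estimates for a fixed displacement are not enough.

First, the iteration count needs the time average of $f$ along the path to grow linearly under \emph{every} translation. A union bound over directions would force $T\gtrsim d$. We instead show that, at each time scale, a translation acts like a change in the mean of a Gaussian. Its cost is a relative entropy that does not depend on $d$.

Second, a grid of spacing $h$ perturbs the force by $h\sqrt d$, which far exceeds the restoring force. We show that the quadrature error of a translation is controlled by the Bregman divergence of that same translation. As a result, the loop moves by only about $h^2d$.

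\subsection{Related work}

\paragraph*{High-accuracy sampling and warm starts.}
The proximal sampler~\cite{LST,CCSW} reduces sampling under a Poincar\'e inequality to well-conditioned strongly log-concave sampling, and we use it once a warm start is found. Recent improvements on~\cite{AC,FYC} include~\cite{ZAC,CCRZ,CCLZa,CCLZb}. The subpolynomial bound is due to~\cite{Ope}. It was extended in~\cite{Guo} to log-Sobolev targets, and to Poincar\'e targets from a warm start.

\paragraph*{Lower bounds.}
We use the Wishart technique of Braverman, Hazan, Simchowitz and Woodworth~\cite{BHSW}. Chewi et al.~\cite{CdLLN} brought it to sampling and proved a bound of $\widetilde\Omega(\min\{\sqrt\kappa\log d,d\})$ for Gaussians. For further recent work see~\cite{Ope,ZS}. To our knowledge, no earlier first-order lower bound for log-concave targets is polynomial in $d$ at bounded condition number.

\paragraph*{Loops and path space.}
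Removing burn-in by closing a Markov chain into a loop is Neal's idea~\cite{Nea}, and is related to coupling from the past~\cite{PW}. Iterating on a whole Langevin path with fixed noise is standard in parallel sampling~\cite{ACV}. Acceleration for a gradient plus a monotone operator is known~\cite{CLO}, as is restarting under sharp growth~\cite{RdA}. Our growth estimate is inspired by regularization by noise~\cite{Dav} and by the variational approach to uniform concentration~\cite{Zhi}. Our quadrature estimate uses the forward--backward decomposition of Lyons and Zheng~\cite{LZ}; related $L^2$ bounds appear in~\cite{AlC}.

\subsection{Organization}
After preliminaries in \S\ref{sec:prelim}, we prove the pathwise estimates in \S\ref{sec:path}. The loop algorithm is in \S\ref{sec:loop}, and the high-accuracy sampler is in \S\ref{sec:high}. The lower bound in \S\ref{sec:lower} can be read independently. Open questions are in \S\ref{sec:disc}, and two short calculations are in the appendix.

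\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

In \S\ref{sec:prelim}--\S\ref{sec:high} we fix $d\ge2$, $\eps\in(0,1/2]$ and $\pi\in\mathcal C(d,\kappa)$. We rescale and translate so that $\beta=1$ and $0$ minimizes $f$. The symbols $C$, $\lesssim$, $O(\cdot)$ and $\Omega(\cdot)$ refer to absolute constants. Let
\[
\lambda=\text{the least power of two above }C_0\,(\kappa+\log(d/\eps)),
\]
where $C_0$ is a large absolute constant, chosen last. An event holds \emph{with high probability} (w.h.p.) if it fails with probability at most $(d\lambda)^{O(1)}e^{-\Omega(\lambda)}$. This is at most $\eps/4$, and the notion is preserved by intersections of $(d\lambda)^{O(1)}$ events.

We write $H=\nabla^2f$ and
\[
\mathsf D_u(x)=f(x+u)-f(x)-\nabla f(x)\cdot u .
\]
Convexity and $1$-smoothness give the cocoercivity inequalities
\begin{equation}\label{eq:coco}
|\nabla f(x+u)-\nabla f(x)|^2\le\min\bigl\{2\,\mathsf D_u(x),\ (\nabla f(x+u)-\nabla f(x))\cdot u\bigr\}.
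\end{equation}

\subsection{The Langevin diffusion}

The diffusion $\D Z_t=-\nabla f(Z_t)\,\D t+\sqrt2\,\D B_t$ is reversible with respect to $\pi$. Let $P_t$ be its semigroup. The Poincar\'e inequality implies that $\operatorname{var}_\pi(P_t\varphi)\le e^{-2t/\kappa}\operatorname{var}_\pi\varphi$, and that
\begin{equation}\label{eq:conc}
\pi\{\varphi-\E_\pi\varphi\ge t\}\le3e^{-t/\sqrt\kappa}\qquad\text{for $1$-Lipschitz }\varphi;
\end{equation}
see~\cite[\S4.2 and \S4.4]{BGL}.

\begin{lemma}\label{lem:basic}
We have $\E_\pi|\nabla f|^2\le d$, $\ \E_\pi H\succeq I/\kappa$, and $\E_\pi|x|\lesssim\kappa d$. In particular $\kappa\ge1$.
\end{lemma}
\begin{proof}
Integration by parts gives $\E_\pi[\nabla f\,\nabla f^{\mathsf T}]=\E_\pi H$ and $\E_\pi[\nabla f\,(x-\E_\pi x)^{\mathsf T}]=I$. The first identity gives the first claim. Cauchy--Schwarz and $\cov\pi\preceq\kappa I$ give the second.

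Gaussians maximize entropy, so the density of $\pi$ at its mode is at least $e^{-d/2}$ times that of $\cN(0,\kappa I)$ at $0$. By smoothness, $\pi\ge(e\kappa)^{-d/2}\cN(0,I)$. Hence $\pi\{|x|\le2\sqrt d\}\ge\frac34(e\kappa)^{-d/2}$. Now apply~\eqref{eq:conc} to $\varphi=-|x|$.
\end{proof}

\section{Pathwise estimates for the Langevin diffusion}\label{sec:path}

Let $S=\lambda^{15}$ and let $(Z_t)_{0\le t\le S}$ be a stationary Langevin diffusion. For a grid $t_i=ih$ and an integer $k\le S/h$, define the quadrature error
\[
\err_k(\varphi)=\sum_{i=1}^k\int_{t_{i-1}}^{t_i}\bigl(\varphi(Z_{t_i})-\varphi(Z_s)\bigr)\,\D s .
\]

\begin{theorem}[Pathwise estimates]\label{thm:path}\leavevmode
\begin{enumerate}
\item[(a)] \emph{Uniform growth.} W.h.p., simultaneously for all $c\in\R^d$,
\[
\frac1S\int_0^S\mathsf D_c(Z_t)\,\D t\ge\frac{|c|}{5\lambda^4}-1 .
\]
\item[(b)] \emph{Synchronization.} If $Z'$ is driven by the same Brownian motion from an independent $Z_0'\sim\pi$, then $|Z_S-Z_S'|\le1$ w.h.p.
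\item[(c)] \emph{Quadrature.} For every Lipschitz $\varphi\in C^1(\R^d)$ and every $a\in\R$,
\[
\E\exp\Bigl(a\err_k(\varphi)-a^2h^2\int_0^{t_k}|\nabla\varphi(Z_t)|^2\,\D t\Bigr)\le1 .
\]
\end{enumerate}
\end{theorem}

\subsection{Time averages and translations}

In this section $\|\cdot\|$ is the operator norm and $\av_L(Q)=\frac1L\int_0^LQ(Z_t)\,\D t$.

\begin{lemma}[Time averages]\label{lem:avg}
Let $Q$ map $\R^d$ to symmetric $d\times d$ matrices of norm at most $1$, and let $L$ be an integer multiple of $r>0$. Then
\[
\E\exp\Bigl(\frac L{Cr}\,\|\av_L(Q-P_rQ)\|^2\Bigr)\le Cd .
\]
\end{lemma}
\begin{proof}
Let $N=L/r$. For $s\in[0,r)$ put $\Sigma_s=\sum_{j=0}^{N-1}(Q-P_rQ)(Z_{s+jr})$. Up to two boundary terms of norm at most $1$, this is the sum of the martingale differences $Q(Z_{s+jr})-P_rQ(Z_{s+(j-1)r})$, each of norm at most $2$. By the matrix Azuma inequality~\cite[Theorem 7.1]{Tro}, their sum exceeds $t$ in norm with probability at most $2d\,e^{-t^2/(32N)}$. Hence $\E\exp(\|\Sigma_s\|^2/(CN))\le Cd$. Since $\av_L(Q-P_rQ)$ is the average of $\Sigma_s/N$ over $s$, Jensen's inequality concludes.
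\end{proof}

Write $H_u=H(\cdot+u)$. We have no modulus of continuity for $H$, but after time $r$ the translation can be moved into the noise. Let $Q_{r,w}(x)$ be the expectation of $H$ at time $r$ along the diffusion started at $x$, conditionally on $\sqrt2B_r=w$.

\begin{lemma}[Translations as Gaussian shifts]\label{lem:shift}
For all $x,u\in\R^d$ and $r>0$,
\[
\Bigl\|P_rH_u(x)-\int Q_{r,w}(x)\,\cN(u,2rI)(\D w)\Bigr\|\le|u|\sqrt r .
\]
\end{lemma}
\begin{proof}
The integral is the expectation of $H$ at time $r$ for the diffusion from $x$ with drift $-\nabla f(\cdot)+u/r$. Adding $tu/r$ to the Langevin diffusion shows that $P_rH_u(x)$ is the same expectation for the drift $-\nabla f(\cdot-tu/r)+u/r$. The two drifts differ by at most $|u|$. By Girsanov's theorem the relative entropy between the two laws is at most $r|u|^2/4$. Apply Pinsker's inequality and $0\preceq H\preceq I$.
\end{proof}

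\subsection{Proof of Theorem~\ref{thm:path}}

Put $r_1=\lambda^2$. Variance decay gives $\E_\pi\|P_{r_1}H-\E_\pi H\|\le\sqrt d\,e^{-\lambda}$. By Lemma~\ref{lem:basic} and Markov's inequality, for each fixed $L$,
\begin{equation}\label{eq:top}
\av_L(P_{r_1}H)\succeq\frac3{4\lambda}\,I\qquad\text{w.h.p.}
\end{equation}

\paragraph*{Part (a).}
Let $\rho=\lambda^{-3}$ and $r_0=2^{-\lambda}$. Let $r$ range over the $O(\lambda)$ powers of two in $[r_0,r_1)$. Then
\begin{equation}\label{eq:tel}
P_{r_0}H_u-P_{r_1}H_u=\sum_r(I-P_r)\,P_rH_u .
\end{equation}
Set $M_{r,w}=\|\av_S(Q_{r,w}-P_rQ_{r,w})\|$. By Lemma~\ref{lem:avg}, Fubini's theorem and Markov's inequality, w.h.p.\ every $r$ satisfies
\[
\int\exp\Bigl(\frac{S}{Cr}M_{r,w}^2\Bigr)\,\cN(0,2rI)(\D w)\le e^\lambda .
\]
This event does not involve $u$. The relative entropy of $\cN(u,2rI)$ with respect to $\cN(0,2rI)$ is $|u|^2/(4r)$. So on this event the Donsker--Varadhan inequality gives, for all $|u|\le\rho$ at once,
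\[
\int M_{r,w}^2\,\cN(u,2rI)(\D w)\lesssim\frac{\rho^2+r\lambda}S .
\]
Combining this with~\eqref{eq:tel} and Lemma~\ref{lem:shift},
\[
\|\av_S(P_{r_0}H_u-P_{r_1}H_u)\|\lesssim\sum_r\Bigl(\rho\sqrt r+\sqrt{\frac{\rho^2+r\lambda}S}\,\Bigr)\lesssim\lambda^{-2}.
\]
Lemma~\ref{lem:shift} and Pinsker's inequality also give $\|P_{r_1}H_u-P_{r_1}H\|\le\rho\sqrt{r_1}+\rho/\sqrt{r_1}\lesssim\lambda^{-2}$ pointwise. With~\eqref{eq:top} we obtain
\[
\av_S(P_{r_0}H_u)\succeq\frac1{2\lambda}\,I\qquad\text{for all }|u|\le\rho .
\]
Since $\mathsf D_u=\int_0^1(1-s)\,u^{\mathsf T}H_{su}u\,\D s$, it follows that $\av_S(P_{r_0}\mathsf D_u)\ge\rho^2/(4\lambda)$ whenever $|u|=\rho$.

It remains to remove $P_{r_0}$. The function $\mathsf D_u$ is $2\rho$-Lipschitz, so $|P_{r_0}\mathsf D_u-\mathsf D_u|\le2\rho\,\omega$, where $\omega(x)=\E[|Z_{r_0}-x|\mid Z_0=x]$. We have $\E_\pi\omega\le3\sqrt{r_0d}$, so $\av_S(\omega)\le\lambda^{-5}$ w.h.p. Therefore $\av_S(\mathsf D_u)\ge\rho^2/(5\lambda)$ for all $|u|=\rho$. The map $c\mapsto\av_S(\mathsf D_c)$ is convex, nonnegative and zero at the origin, so (a) follows.

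\paragraph*{Part (b).}
Let $L=\lambda^6$. By Lemma~\ref{lem:avg}, $\|\av_L(H-P_{r_1}H)\|\lesssim\lambda^{-3/2}$ w.h.p. So $\av_L(H)\succeq I/(2\lambda)$ w.h.p., by~\eqref{eq:top}.

The Jacobian $J_t$ of the flow solves $\dot J_t=-H(Z_t)J_t$, and so $\|J_t\|\le1$. For a unit vector $v$ put
\[
a=1-|J_Lv|^2=2\int_0^L|H(Z_t)^{1/2}J_tv|^2\,\D t .
\]
By Cauchy--Schwarz, $|J_tv-v|^2\le La/2$ for $t\le L$. Thus
\[
\frac L{2\lambda}\le\int_0^L|H(Z_t)^{1/2}v|^2\,\D t\le a+L^2a ,
\]
which gives $\|J_L\|^2\le1-1/(4\lambda^7)$. By stationarity the same holds w.h.p.\ on each of the $\lambda^9$ consecutive windows of length $L$ in $[0,S]$. Hence $\|J_S\|^2\le e^{-\lambda^2/4}$ w.h.p., and $\E\|J_S\|^2\le(d\lambda)^{O(1)}e^{-\Omega(\lambda)}$.

For a fixed Brownian path, apply the Poincar\'e inequality to each coordinate of the flow map. This gives $\E|Z_S-Z_S'|^2\le2\kappa d\,\E\|J_S\|^2$, and Markov's inequality concludes.

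\paragraph*{Part (c).}
By mollification we may assume that $\varphi$ is smooth. By reversibility, $\hat Z_t=Z_{t_k-t}$ is a Langevin diffusion driven by a Brownian motion $\hat B$ in its own filtration. Apply It\^o's formula to $\varphi(Z)$ and to $\varphi(\hat Z)$, and subtract. The drift terms cancel, leaving
\[
\varphi(Z_t)-\varphi(Z_s)=\frac1{\sqrt2}\Bigl(\int_s^t\nabla\varphi(Z)\cdot\D B-\int_{t_k-t}^{t_k-s}\nabla\varphi(\hat Z)\cdot\D\hat B\Bigr).
\]
Let $\sigma(t)=t-t_{i-1}\in[0,h]$ for $t\in(t_{i-1},t_i]$. Then $\err_k(\varphi)=(M-\hat M)/\sqrt2$, where
\[
M=\int_0^{t_k}\sigma(t)\,\nabla\varphi(Z_t)\cdot\D B_t,\qquad\hat M=\int_0^{t_k}\sigma(t_k-t)\,\nabla\varphi(\hat Z_t)\cdot\D\hat B_t .
\]
Both quadratic variations are at most $V=h^2\int_0^{t_k}|\nabla\varphi(Z_t)|^2\,\D t$. So $\exp(\sqrt2aM-a^2V)$ and $\exp(-\sqrt2a\hat M-a^2V)$ each have mean at most $1$. Cauchy--Schwarz gives (c). \qed

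\section{Warm starts with \texorpdfstring{$\widetilde O(\sqrt d)$}{sqrt(d)} complexity}\label{sec:loop}

Put $T=2S=2\lambda^{15}$.

\begin{theorem}[Reaching a stationary point of the diffusion]\label{thm:loop}
There is an algorithm that makes $\lambda^{O(1)}d^{1/2}$ gradient queries and whose output $\hat X$ can be coupled with $Y\sim\pi$ so that $|\hat X-Y|\le T^9$ w.h.p.
\end{theorem}

One Gaussian convolution turns this into a R\'enyi guarantee, as we explain in \S\ref{sec:high}.

\subsection{The accelerated loop algorithm}

Fix a Brownian motion $B$ on $[0,T]$. For a power of two $h\le1$, let $n=T/h$ and $t_i=ih$. A \emph{loop} is a tuple $X=(X_1,\dots,X_n)\in(\R^d)^n$, with the convention $X_0=X_n$. We use the inner product $\langle U,V\rangle=\frac1n\sum_iU_i\cdot V_i$, its norm $\|\cdot\|$, and $\|U\|_\infty=\max_i|U_i|$. Vectors in $\R^d$ are identified with constant loops. We write $\bar U=\frac1n\sum_iU_i$ and $\tilde U=U-\bar U$. Define
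\[
(AX)_i=\frac{X_i-X_{i-1}}h,\qquad\xi_i=\frac{\sqrt2\,(B_{t_i}-B_{t_{i-1}})}h,\qquad\bff(X)=\frac1n\sum_if(X_i).
\]
The function $\bff$ is convex and $1$-smooth. Its gradient $(\nabla f(X_i))_i$ costs $n$ queries. Summation by parts and the triangle inequality give
\begin{equation}\label{eq:A}
\overline{AU}=0,\qquad\langle AU,U\rangle=\frac h2\|AU\|^2\ge0,\qquad\|\tilde U\|_\infty\le T\,\|AU\| .
\end{equation}

The implicit Euler scheme, closed into a loop, reads $AX+\nabla\bff(X)=\xi$. Given a guess $X^0$ and $0<\mu\le1/4$, we solve its regularization
\begin{equation}\label{eq:loop}
\nabla\bff(X)+M(X)=0,\qquad M(X)=AX-\xi+\mu\,(X-X^0).
\end{equation}
The left side is continuous and strongly monotone, so there is a unique solution $X$. With $\tau=\sqrt\mu$ and $x_0=z_0=X^0$, iterate
\begin{equation}\label{eq:nest}
\begin{gathered}
w_k=(1-\tau)x_k+\tau z_k,\qquad\nabla\bff(w_k)+M(z_{k+1})+\tau\,(z_{k+1}-z_k)=0,\\
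x_{k+1}=(1-\tau)x_k+\tau z_{k+1}.
\end{gathered}
\end{equation}
The equation for $z_{k+1}$ is a cyclic bidiagonal linear system. The following standard estimate is proved in Appendix~\ref{app:solver}.

\begin{lemma}[Acceleration]\label{lem:solver}
$\|z_k-X\|^2\le\frac2\mu\,(1-\sqrt\mu)^k\,\|X^0-X\|^2$.
\end{lemma}

\paragraph*{The algorithm.}
Start with $X^0=0$ and $D=2^{\lceil\log_2d\rceil}T^9$. Use the same Brownian motion throughout, and repeat the following stage.
\begin{enumerate}
\item Let $h\le1$ be the largest power of two with $h^2d\le D/T^8$, and let $\mu=1/(T^4D)$.
\item Run~\eqref{eq:nest} for $\lceil\lambda/\sqrt\mu\rceil$ iterations, and call the last iterate $z$.
\item If $D=T^9$, output the last point of the loop $z$. Otherwise halve $D$. For each point $t\in(t_{i-1},t_i]$ of the next grid, set the next guess at time $t$ to the $i$th point of $z$ minus $\sqrt2\,(B_{t_i}-B_t)$.
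\end{enumerate}
There are $O(\log d)$ stages, and always $h\ge1/(2\sqrt d)$. Since $1/h\le1+2T^4\sqrt{d/D}$ and $D\le2dT^9$, a stage costs
\begin{equation}\label{eq:cost}
\frac Th\,\Bigl\lceil\frac\lambda{\sqrt\mu}\Bigr\rceil\le\lambda^{O(1)}\bigl(1+\sqrt{d/D}\bigr)\sqrt D\le\lambda^{O(1)}\sqrt d\qquad\text{queries.}
\end{equation}

\subsection{A stationary reference loop}

Let $\Phi_1$ and $\Phi_2$ be the Langevin flow maps driven by $B$ on $[0,S]$ and on $[S,T]$. They are independent. Take $U_1,U_2\sim\pi$, independent of each other and of $B$, and set $a_1=\Phi_2(U_2)$ and $a_2=\Phi_1(U_1)$. Let $Y_t$ be the diffusion started from $a_1$ on $(0,S]$, and the diffusion started from $a_2$ on $(S,T]$.

The point $a_1$ has law $\pi$ and is independent of $U_1$ and of the noise on $[0,S]$. The symmetric statement holds for $a_2$. So each half of $Y$ is exactly stationary, and $Y_T\sim\pi$. By Theorem~\ref{thm:path}(b), w.h.p.\ the two jumps
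\[
j_1=a_1-Y_T=\Phi_2(U_2)-\Phi_2(a_2),\qquad j_2=a_2-Y_S=\Phi_1(U_1)-\Phi_1(a_1)
\]
have norm at most $1$. For a given grid define
\[
\bY=(Y_{t_1},\dots,Y_{t_n}),\qquad\zeta=A\bY+\nabla\bff(\bY)-\xi,\qquad\eta=T^2\,(h^2d+1),
\]
\[
\Gamma(U)=\bff(\bY+U)-\bff(\bY)-\langle\nabla\bff(\bY)-\bar\zeta,\,U\rangle .
\]
The function $\Gamma$ is convex and $1$-smooth, with $\Gamma(0)=0$ and $\nabla\Gamma(0)=\bar\zeta$.

\begin{lemma}[Properties of the reference loop]\label{lem:ref}
W.h.p., the following hold for every power of two $h\in[1/(2\sqrt d),1]$ and every $i$.
\begin{enumerate}
\item[(i)] $|h\sum_{l\le i}\zeta_l|\le\sqrt\eta/2$.
\item[(ii)] $\Gamma(c)\ge|c|/T-\eta$ for all $c\in\R^d$.
\item[(iii)] $|Y_{t_i}|\le\lambda^2d$ and $\int_{t_{i-1}}^{t_i}|\nabla f(Y_t)|\,\D t\le h\lambda^2\sqrt d$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Langevin equation,
\begin{equation}\label{eq:zeta}
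h\zeta_i=\int_{t_{i-1}}^{t_i}\bigl(\nabla f(Y_{t_i})-\nabla f(Y_s)\bigr)\,\D s+j_1\mathbf 1_{i=1}+j_2\mathbf 1_{i=n/2+1}.
\end{equation}

(i) On each half, apply Theorem~\ref{thm:path}(c) to $\varphi=v\cdot\nabla f$, where $v$ ranges over a $\frac12$-net of the unit sphere of size $5^d$. Here $|\nabla\varphi|\le1$. Taking $a=\sqrt{(d+\lambda)/(h^2S)}$ shows that w.h.p.\ all partial sums of the integrals in~\eqref{eq:zeta} have norm $O(h\sqrt{S(d+\lambda)})$. Adding the two jumps gives (i).

(ii) Let $\varphi_c=f(\cdot+c)-f$, and let $\err(\varphi_c)$ be the sum of its quadrature errors on the two halves. Summing~\eqref{eq:zeta} over $i$ gives the identity
\[
T\,\Gamma(c)=\int_0^T\mathsf D_c(Y_t)\,\D t+\err(\varphi_c)+(j_1+j_2)\cdot c .
\]
Let $R=T\eta$, and take a $\frac1{2R}$-net of the ball $\{|c|\le R\}$ of size at most $e^{d\lambda}$. By~\eqref{eq:coco}, $|\nabla\varphi_c|^2\le2\mathsf D_c$. Theorem~\ref{thm:path}(c) with $a=-1/(4h^2)$ and a union bound show that, w.h.p., every net point satisfies
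\[
\err(\varphi_c)\ge-\frac12\int_0^T\mathsf D_c(Y_t)\,\D t-16h^2d\lambda .
\]
By Theorem~\ref{thm:path}(a), every net point therefore satisfies
\[
\Gamma(c)\ge\frac{|c|}{10\lambda^4}-1-h^2d-\frac{2|c|}T\ge\frac{2|c|}T-(h^2d+1).
\]
By (i) and smoothness, $\Gamma$ is $2R$-Lipschitz on the ball. So $\Gamma(c)\ge2|c|/T-\eta$ on the whole ball. On its boundary this reads $\Gamma(c)\ge|c|/T$, and convexity extends that inequality to $|c|\ge R$.

(iii) The first bound follows from Lemma~\ref{lem:basic} and~\eqref{eq:conc}. These also give $\E_\pi\exp(|\nabla f|/(2\sqrt{\kappa d}))\lesssim1$. The second bound then follows from Jensen's inequality in time and Markov's inequality.
\end{proof}

\subsection{Stability of the loop equation}

The next lemma is deterministic.

\begin{lemma}[Stability]\label{lem:stab}
Assume (i) and (ii) of Lemma~\ref{lem:ref}. If $\|X^0-\bY\|\le D$ and $T\eta\le D$, then the solution of~\eqref{eq:loop} satisfies
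\[
\|X-\bY\|_\infty\lesssim T^3E,\qquad\text{where }E=\mu D^2+T^2\eta .
\]
\end{lemma}
\begin{proof}
\emph{Step 1: absorbing the residual.}
Put $p_i=h\sum_{l\le i}(\zeta_l-\bar\zeta)$. Then $Ap=\zeta-\bar\zeta$, and (i) gives $\|p\|_\infty\le\sqrt\eta$ and $|\bar\zeta|\le\sqrt\eta$.

Let $c_0$ minimize $\Gamma$ over constant loops, and let $e=\nabla\Gamma(c_0)$. Then $\bar e=0$. By (ii), $-\eta\le\Gamma(c_0)\le0$ and $|c_0|\le T\eta$. Cocoercivity gives $\|e-\bar\zeta\|^2\le-2\Gamma(c_0)\le2\eta$, so $\|e\|\le3\sqrt\eta$.

Write $U=X-\bY$, $V=U+p$, $r=X-X^0$ and $g=\nabla\Gamma(U)-e$. Equation~\eqref{eq:loop} becomes
\begin{equation}\label{eq:bal}
g+e+AV+\mu r=0 .
\end{equation}

\emph{Step 2: an energy estimate.}
Let $\mathcal E=\langle g,U-c_0\rangle+\frac\mu2\|r\|^2$. Cocoercivity gives $\|g\|^2\le\langle g,U-c_0\rangle\le\mathcal E$. By~\eqref{eq:A} and~\eqref{eq:bal},
\begin{equation}\label{eq:osc}
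\|\tilde V\|_\infty\le T\,(\|g\|+\|e\|+\mu\|r\|)\le3T\,(\sqrt{\mathcal E}+\sqrt\eta).
\end{equation}
Next, $\|V-c_0-r\|=\|X^0-\bY+p-c_0\|\le3D$, so $\langle r,V-c_0\rangle\ge\frac12\|r\|^2-5D^2$. Also $\langle AV,V-c_0\rangle\ge0$ by~\eqref{eq:A}. Pairing~\eqref{eq:bal} with $V-c_0$ therefore gives
\[
\mathcal E\le5\mu D^2-\langle g,p\rangle-\langle e,\tilde V\rangle\le5\mu D^2+\sqrt{\mathcal E\eta}+9T\sqrt\eta\,(\sqrt{\mathcal E}+\sqrt\eta).
\]
Hence $\mathcal E\lesssim E$. By~\eqref{eq:osc}, $\|\tilde U\|_\infty\lesssim T\sqrt E$.

\emph{Step 3: the mean.}
By convexity,
\[
\Gamma(U)\le\Gamma(c_0)+\langle g+e,U-c_0\rangle\le\mathcal E+\|e\|\,\|\tilde U\|\lesssim E .
\]
By smoothness and $\langle\bar\zeta,\tilde U\rangle=0$, we have $\Gamma(-\tilde U)\le\frac12\|\tilde U\|^2\lesssim T^2E$. Since $\bar U/2$ is the midpoint of $U$ and $-\tilde U$, it follows that $\Gamma(\bar U/2)\lesssim T^2E$. Now (ii) gives $|\bar U|\lesssim T^3E$. As $E\ge1$, the lemma follows.
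\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loop}]
The query count is~\eqref{eq:cost}. On the event of Lemma~\ref{lem:ref}, we show by induction that $\|X^0-\bY\|_\infty\le D$ at the start of every stage. This holds initially by (iii).

The choices of $h$ and $\mu$, together with $D\ge T^9$, give $\mu D^2=D/T^4$ and $T^2\eta\le2D/T^4$. Lemma~\ref{lem:stab} then gives $\|X-\bY\|_\infty\le CD/T\le D/4$. By Lemma~\ref{lem:solver},
\[
\|z-X\|_\infty^2\le\frac{2n}\mu\,e^{-\lambda}\,(2D)^2\le1 .
\]
For $t\in(t_{i-1},t_i]$ we have $Y_t=Y_{t_i}-\sqrt2(B_{t_i}-B_t)+\int_t^{t_i}\nabla f(Y_s)\,\D s$. So by (iii), passing to the next grid adds an error of at most $h\lambda^2\sqrt d\le\sqrt D$. The total is at most $D/4+1+\sqrt D\le D/2$, which completes the induction. In the last stage the output is within $T^9$ of $Y_T\sim\pi$.
\end{proof}

\section{High-accuracy sampling with \texorpdfstring{$\widetilde O(\sqrt d)$}{sqrt(d)} complexity}\label{sec:high}

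\begin{theorem}[High-accuracy sampling from the mode]\label{thm:upper}
There is an algorithm that, for every $\pi\in\mathcal C(d,\kappa)$ and $\eps\in(0,1/2]$, given $\beta$, $\kappa$ and a minimizer of $f$, outputs a point whose law is within $\eps$ of $\pi$ in total variation. On every execution it makes at most
\[
d^{1/2}\,\bigl(\kappa\log(d/\eps)\bigr)^{O(1)}
\]
first-order queries. The same holds if $\kappa$ only bounds $\beta\,\|\cov\pi\|_{\rm op}$.
\end{theorem}

The algorithm runs the proximal sampler from the point $\hat X$ of Theorem~\ref{thm:loop}. One iteration draws $y\sim\cN(x,I/2)$ and then draws the next $x$ from $\pi_y\propto\exp(-f-|\cdot-y|^2)$. We use two known facts.
\begin{itemize}
\item Each exact iteration multiplies $\chi^2(\cdot\,\|\,\pi)$ by at most $(1+\frac1{2\kappa})^{-2}$~\cite{CCSW}.
\item The potential of $\pi_y$ has Hessian between $2I$ and $3I$. Given a point within distance $R\ge2$ of its mode, such a target can be sampled to total variation error $\eps'$ with $d^{1/2}\log^{O(1)}(dR/\eps')$ queries~\cite[Theorem D.1]{AC}.
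\end{itemize}

\begin{proof}
Let $D=T^9$. Let $X'=\hat X$ if $|\hat X-Y|\le D$, and $X'=Y$ otherwise. Replacing $\hat X$ by $X'$ costs at most $\eps/4$ in total variation, and $|X'-Y|\le D$ always.

We now use the shift-reduction argument of~\cite{FMTT,AC}. By joint convexity of $\chi^2$ and its formula for Gaussians,
\[
1+\chi^2\bigl(\operatorname{law}(X')*\cN(0,I/2)\,\big\|\,\pi*\cN(0,I/2)\bigr)\le\E\,e^{2|X'-Y|^2}\le e^{2D^2}.
\]
By data processing this bound persists along the exact chain started at $X'$. After $N=O(\kappa(D^2+\lambda))=\lambda^{O(1)}$ iterations, that chain is within $\eps/4$ of $\pi$.

The mode of $\pi_y$ is within $|\nabla f(y)|$ of $y$. By Cauchy--Schwarz and Lemma~\ref{lem:basic}, each $y$ in the exact chain has $\E|\nabla f(y)|\le2e^{D^2}\sqrt d$. So, except with probability $\eps/4$, all these distances are at most $R=8Ne^{D^2}\sqrt d/\eps$. Implement each draw from $\pi_y$ starting at $y$, with this $R$ and with $\eps'=\eps/(4N)$. Since $\log R=\lambda^{O(1)}$, the total cost is $\lambda^{O(1)}d^{1/2}$. Coupling the implemented and exact chains bounds the total error by $\eps$.

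The last assertion follows from $C_{\mathsf{PI}}\lesssim\|\cov\pi\|_{\rm op}\log d$~\cite{Kla}.
\end{proof}

\section{A matching lower bound}\label{sec:lower}

\begin{theorem}[Lower bound from the mode]\label{thm:lower}
There are absolute constants $\kappa_0,d_0,c>0$ such that the following holds for $\kappa\ge\kappa_0$ and $d\ge d_0$. Suppose that a randomized algorithm makes at most $q$ first-order queries and has total variation error at most $1/2$ on every $\pi\in\mathcal C(d,\kappa)$ with $\nabla f(0)=0$. Then $q\ge c\min\{\sqrt{\kappa d},\,d\}$.
\end{theorem}

Notation in this section is independent of \S\ref{sec:path}--\S\ref{sec:high}. The hard target is nearly a product measure, centered at the solution of a linear system of size about $\sqrt{\kappa d}$. Away from that solution, the product structure is hidden under the residual norm. Finally, the bottom of the potential is flattened so that the origin is a minimizer.

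\subsection{Background on Wishart matrices}

Let $W=G^{\mathsf T}G$, where $G$ is an $n\times n$ standard Gaussian matrix. Let $\lambda_j$ and $\theta_j$ be its eigenvalues and eigenvectors. Put
\[
Q(z)=z^{\mathsf T}Wz-2z_1,\qquad z^*=W^{-1}e_1,\qquad\gamma=e_1^{\mathsf T}W^{-1}e_1,\qquad\rho(z)=|G(z-z^*)| .
\]
Then $Q=\rho^2-\gamma$. The next lemma is proved in Appendix~\ref{app:wishart}.

\begin{lemma}\label{lem:wishart}
(a) There is an absolute constant $K\ge1$ such that, for large $n$, with probability at least $0.99$,
\begin{equation}\label{eq:good}
\|W\|_{\rm op}\le9n,\qquad\tr W^{-1}\le Kn,\qquad1/K\le\gamma\le K .
\end{equation}
(b) If an algorithm adaptively queries $Wv$ for $q\le n-2$ vectors $v$, and $V$ is their span, then $\E[-\min_VQ]\le q/(n-q-1)$.
\end{lemma}

\subsection{The hard family}

Fix a convex $C^2$ function $\chi$ with $\chi(t)=0$ for $t\le-1$ and $\chi(t)=t$ for $t\ge1$. Then $0\le\chi'\le1$ and $\chi(t)\ge\max\{t,0\}$. Define the absolute constants
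\[
\delta=\frac{\sqrt{2K}-\sqrt{2K-1/K}}8,\qquad\tau=\frac12\Bigl(1+\frac{\sqrt{2K}}{7\delta}\Bigr)^{-1},\qquad L=\frac{600}{\delta^2}.
\]
Let $w\in(0,1]$ and $\Delta=d/(8\sqrt{2K}+16)$. Let $n=\lfloor c_1\min\{\sqrt d/w,\,d\}\rfloor$, where the absolute constant $c_1\le1/2$ is small enough that $Ln^2\le\tau^2\Delta^2/2$. Assume~\eqref{eq:good}, and set
\[
a^2=\frac{\tau^2\Delta^2}{2Kn},\qquad a_j^2=a^2+Ln\lambda_j,\qquad s=\frac aw,\qquad b=\sqrt{2K-\gamma}\ge1 .
\]
These choices give
\begin{equation}\label{eq:weights}
\sum_j\frac{a_j^2}{\lambda_j}\le\tau^2\Delta^2,\qquad\sum_j\frac{\lambda_j}{a_j^2}\le\frac1L .
\end{equation}
For $z\in\R^n$ define
\begin{align*}
F_1(z)&=\sqrt{Q(z)+2K}=\sqrt{\rho(z)^2+b^2},\\
F_2(z)&=b+2\delta+\frac1\Delta\sum_j\log\cosh\bigl(a_j\,\theta_j\cdot(z-z^*)\bigr),
\end{align*}
and their smoothed maximum $F=F_1+\delta\,\chi((F_2-F_1)/\delta)$. For $(m,y)\in\R^n\times\R^{d-n}$ define
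\[
g(m,y)=\Delta F(m/s)+\frac{|y|^2}2,\qquad f=\Delta\,\chi\Bigl(\frac g\Delta-\sqrt{2K}-1\Bigr).
\]
Call $(m,y)$ \emph{informative} if $F_1(m/s)<\sqrt{2K}-\delta$. Equivalently, $Q(m/s)<-\delta'$, where $\delta'=2K-(\sqrt{2K}-\delta)^2>0$.

\begin{lemma}[Properties of the hard family]\label{lem:hard}
Assume~\eqref{eq:good}, and let $\pi\propto\exp(-f)$. For large $d$:
\begin{enumerate}
\item[(a)] $F=F_1$ in a neighborhood of every uninformative point.
\item[(b)] $f$ is convex, $O(1)$-smooth, and minimized at the origin.
\item[(c)] A sample from $\pi$ is informative with probability at least $0.99$, and $C_{\mathsf{PI}}(\pi)\lesssim1/w^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By $\log\cosh t\le|t|$, Cauchy--Schwarz and~\eqref{eq:weights}, we have $F_2\le b+2\delta+\tau\rho$. Since $b\le\sqrt{2K}-8\delta$, an uninformative point has $F_1-b\ge7\delta$. At such a point $\tau\rho\le\tau F_1\le(F_1-b)/2$. Hence $F_2-F_1\le2\delta-(F_1-b)/2\le-3\delta/2$.

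(b) The function $F$ is a convex nondecreasing function of the convex functions $F_1$ and $F_2$. So $F$, $g$ and $f$ are convex. The origin is uninformative, so $g(0)=\Delta\sqrt{2K}$ and $f(0)=0=\min f$.

We have $\nabla^2F_1\preceq W/b\preceq9nI$ and $|\nabla F_1|^2\le9n$. Also $\Delta\nabla^2F_2\preceq(a^2+9Ln^2)I$, and $|\nabla F_2|^2\le\sum_ja_j^2/\Delta^2\le9n$ by~\eqref{eq:weights}. So the Hessian of $m\mapsto\Delta F(m/s)$ has norm
\[
\lesssim\frac{\Delta n+a^2+n^2}{s^2}\lesssim w^2\Bigl(1+\frac{n^2}d\Bigr)\lesssim1 .
\]
Thus $g$ is nonnegative and $O(1)$-smooth, which implies $|\nabla g|^2\lesssim g$. In the formula $\nabla^2f=\chi'\,\nabla^2g+\Delta^{-1}\chi''\,\nabla g\nabla g^{\mathsf T}$, the factor $\chi''$ vanishes unless $g\lesssim\Delta$. So $f$ is $O(1)$-smooth.

(c) Let $\nu\propto\exp(-g_2)$, where $g_2(m,y)=\Delta F_2(m/s)+|y|^2/2$. Under $\nu$, the vector $y$ is standard Gaussian, and the coordinates $\theta_j\cdot(m-sz^*)$ are independent with densities proportional to $1/\cosh(a_jt/s)$. Since $a_j/s\ge w$, tensorization gives $C_{\mathsf{PI}}(\nu)\lesssim1/w^2$.

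The density proportional to $1/\cosh t$ has variance less than $3$, so $\E_\nu\rho(m/s)^2\le3/L$ by~\eqref{eq:weights}. Since also $d-n\ge d/2$, the set
\[
\mathcal A=\{\rho(m/s)\le\delta,\ |y|^2\ge d/4\}
\]
has $\nu(\mathcal A)\ge0.99$. Every point of $\mathcal A$ is informative, because $F_1\le b+\rho$.

Everywhere, $f\ge g_2-\Delta(\sqrt{2K}+1)$. Equality holds on $\mathcal A$, since there $F_2-F_1\ge\delta$ and $g\ge d/8=\Delta(\sqrt{2K}+2)$. Therefore $\pi(\mathcal A)\ge\nu(\mathcal A)$ and $\D\pi/\D\nu\le1/\nu(\mathcal A)\le2$. In particular, every $1$-Lipschitz function has variance $O(1/w^2)$ under $\pi$. By E.~Milman's theorem~\cite{Mil}, the Poincar\'e constant of a log-concave measure is at most an absolute constant times the largest such variance.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

By Lemma~\ref{lem:hard}, there is an absolute constant $\kappa_0$ such that $\pi\in\mathcal C(d,\kappa_0/w^2)$ whenever~\eqref{eq:good} holds. Take $w^2=\kappa_0/\kappa$. We may assume that $q+1\le n/2$. Treat the output of the sampler as one more query.

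Given a matrix--vector oracle for $W$, simulate the sampler as follows. At a query $(m,y)$, request $Wm$ and compute $Q(m/s)$. If $Q(m/s)<-\delta'$, stop and declare success. Otherwise return the value and gradient given by the formula for $f$, with $F_1$ in place of $F$. These depend on $W$ only through $Wm$.

When~\eqref{eq:good} holds, Lemma~\ref{lem:hard}(a) shows that the simulation agrees with the true run up to its first informative query. By Lemma~\ref{lem:hard}(c), the true output is informative with probability at least $0.49$. So the simulation succeeds with probability at least $0.48$. By Lemma~\ref{lem:wishart}(b) and Markov's inequality,
\[
0.48\le\frac{q+1}{\delta'\,(n-q-2)} .
\]
Hence $q\gtrsim n\gtrsim\min\{\sqrt{\kappa d},d\}$. \qed

\begin{remark}
For any constant $M$, the same bound (with constants depending on $M$) applies to producing a law $\mu$ with $\chi^2(\mu\,\|\,\pi)\le M$. Indeed, $\mu(\mathcal A^c)\le\sqrt{(1+M)\,\pi(\mathcal A^c)}$, and increasing $L$ makes $\pi(\mathcal A^c)$ as small as needed.
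\end{remark}

\section{Discussion}\label{sec:disc}

\begin{itemize}
\item \textbf{Is $\sqrt{\kappa d}$ the right answer for all $\kappa\le d$?} Our analysis loses powers of $\kappa$ because it compares the loop with its rigid translates. An optimal method would presumably also need momentum within the dynamics. However, the second-order Langevin equation does not give a monotone loop equation in the inner product used here.
\item \textbf{What if the mean is known?} The lower bound hides the location of the bulk of $\pi$. It does not rule out $d^{o(1)}$ queries when the algorithm is given the exact mean rather than the mode.
\end{itemize}

\appendix
\section{Deferred details}

\subsection{Proof of Lemma~\ref{lem:solver}}\label{app:solver}

Let $\psi(x)=\bff(x)-\bff(X)-\langle\nabla\bff(X),x-X\rangle$. It is nonnegative, convex and $1$-smooth, and $\psi(X)=0$. Since $x_{k+1}-w_k=\tau(z_{k+1}-z_k)$, smoothness followed by convexity gives
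\[
\psi(x_{k+1})\le(1-\tau)\,\psi(x_k)+\tau\,\langle\nabla\psi(w_k),z_{k+1}-X\rangle+\frac\mu2\|z_{k+1}-z_k\|^2 .
\]
By~\eqref{eq:loop} and~\eqref{eq:nest}, $\nabla\psi(w_k)=-(M(z_{k+1})-M(X))-\tau(z_{k+1}-z_k)$. The map $M$ is $\mu$-strongly monotone by~\eqref{eq:A}. Substituting and expanding the square,
\[
\psi(x_{k+1})+\frac\mu2(1+2\tau)\,\|z_{k+1}-X\|^2\le(1-\tau)\,\psi(x_k)+\frac\mu2\|z_k-X\|^2 .
\]
Since $\tau\le1/2$, we have $(1-\tau)(1+2\tau)\ge1$. So the left side contracts by the factor $1-\tau$ at each step. Its initial value is at most $\|X^0-X\|^2$. \qed

\subsection{Proof of Lemma~\ref{lem:wishart}}\label{app:wishart}

(a) The bound on $\|W\|_{\rm op}$ is standard. The quantity $1/\gamma$ is the squared distance from the first column of $G$ to the span of the others, so it has the $\chi^2_1$ law. Given the eigenvalues, $\gamma=\sum_ju_j^2/\lambda_j$ with $u$ uniform on the sphere. Its conditional second moment is at most three times its squared conditional mean. By the Paley--Zygmund inequality, $\gamma\ge\tr(W^{-1})/(2n)$ with conditional probability at least $1/12$. So $\Pr(\tr W^{-1}>Kn)\le12\Pr(\gamma>K/2)$. Take $K$ large.

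(b) We may assume that the algorithm is deterministic and that its queries are orthonormal. Let $V_j$ be the span of the first $j$ queries, let $z_j$ minimize $Q$ on $V_j$, and let $r_j=e_1-Wz_j\in V_j^\perp$. These are determined by the first $j$ answers. Let $W_j$ be the Schur complement of $W$ on $V_j^\perp$. Then
\[
\min_{v\in V_j}Q(v+u)=Q(z_j)+u^{\mathsf T}W_ju-2\,r_j\cdot u\qquad\text{for }u\in V_j^\perp .
\]
By~\cite[Lemma 3.4]{BHSW}, conditionally on the first $j$ answers, $W_j$ has the law of $G'^{\mathsf T}G'$ for a $k\times k$ standard Gaussian matrix $G'$, where $k=n-j$.

Thus the next query $v$ satisfies $W_jv=\sigma v+\sqrt\sigma\,\omega$, where $\sigma\sim\chi_k^2$ and $\omega$ is an independent standard Gaussian in $V_{j+1}^\perp$. Put $t=r_j\cdot v$. Then
\[
Q(z_j)-Q(z_{j+1})=\frac{t^2}\sigma,\qquad r_{j+1}=(r_j-tv)-\frac{t\,\omega}{\sqrt\sigma}.
\]
Since $\E[1/\sigma]=1/(k-2)$, both $Q(z_j)-Q(z_{j+1})$ and $|r_{j+1}|^2-|r_j|^2$ have conditional mean $t^2/(k-2)\le|r_j|^2/(k-2)$. Therefore
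\[
\E[-Q(z_q)]=\E|r_q|^2-1\le\prod_{j=0}^{q-1}\frac{n-j-1}{n-j-2}-1=\frac q{n-q-1}.\qquad\qed
\]

\small
\begin{thebibliography}{CCLZ26b}
\bibitem[AC18]{AlC} R.~Altmeyer and J.~Chorowski. Estimation error for occupation time functionals of stationary Markov processes. \emph{Stochastic Process.\ Appl.}, 2018.
\bibitem[AC23]{AC} J.~M.~Altschuler and S.~Chewi. Faster high-accuracy log-concave sampling via algorithmic warm starts. arXiv, February 2023.
\bibitem[ACV24]{ACV} N.~Anari, S.~Chewi and T.-D.~Vuong. Fast parallel sampling under isoperimetry. \emph{COLT}, 2024.
\bibitem[BGL14]{BGL} D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and geometry of Markov diffusion operators}. Springer, 2014.
\bibitem[BHSW20]{BHSW} M.~Braverman, E.~Hazan, M.~Simchowitz and B.~Woodworth. The gradient complexity of linear regression. \emph{COLT}, 2020.
\bibitem[CCLZ26a]{CCLZa} F.~Chen, S.~Chewi, J.~Lu and M.~S.~Zhang. Accelerated high-accuracy sampling from a warm start via the proximal bouncy particle sampler. arXiv:2609.06905.
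\bibitem[CCLZ26b]{CCLZb} F.~Chen, S.~Chewi, J.~Lu and M.~S.~Zhang. High-accuracy simulation of Picard HMC, part I: Gaussian cloud correction. arXiv:2609.38710.
\bibitem[CCRZ26]{CCRZ} F.~Chen, S.~Chewi, A.~Rakhlin and M.~S.~Zhang. Exact simulation of diffusions and improved algorithms for log-concave sampling. arXiv:2608.05022.
\bibitem[CCSW22]{CCSW} Y.~Chen, S.~Chewi, A.~Salim and A.~Wibisono. Improved analysis for a proximal algorithm for sampling. \emph{COLT}, 2022.
\bibitem[CLO17]{CLO} Y.~Chen, G.~Lan and Y.~Ouyang. Accelerated schemes for a class of variational inequalities. \emph{Math.\ Program.}, 2017.
\bibitem[CdL+24]{CdLLN} S.~Chewi, J.~de Dios Pont, J.~Li, C.~Lu and S.~Narayanan. Query lower bounds for log-concave sampling. \emph{J.~ACM}, 2024.
\bibitem[Dav07]{Dav} A.~M.~Davie. Uniqueness of solutions of stochastic differential equations. \emph{Int.\ Math.\ Res.\ Not.}, 2007.
\bibitem[FYC23]{FYC} J.~Fan, B.~Yuan and Y.~Chen. Improved dimension dependence of a proximal algorithm for sampling. \emph{COLT}, 2023.
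\bibitem[FMTT18]{FMTT} V.~Feldman, I.~Mironov, K.~Talwar and A.~Thakurta. Privacy amplification by iteration. \emph{FOCS}, 2018.
\bibitem[GYH+26]{Guo} W.~Guo, B.~Yuan, Y.~He, J.~Liang, M.~Tao and Y.~Chen. Subpolynomial-query proximal sampling beyond log-concavity. arXiv:2611.03442.
\bibitem[Kla23]{Kla} B.~Klartag. Logarithmic bounds for isoperimetry and slices of convex sets. \emph{Ars Inveniendi Analytica}, 2023.
\bibitem[LST21]{LST} Y.~T.~Lee, R.~Shen and K.~Tian. Structured logconcave sampling with a restricted Gaussian oracle. \emph{COLT}, 2021.
\bibitem[LZ88]{LZ} T.~J.~Lyons and W.~Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158, 1988.
\bibitem[Mil09]{Mil} E.~Milman. On the role of convexity in isoperimetry, spectral gap and concentration. \emph{Invent.\ Math.}, 2009.
\bibitem[Nea02]{Nea} R.~M.~Neal. Circularly-coupled Markov chain sampling. Technical report, University of Toronto, 2002.
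\bibitem[Ope26]{Ope} OpenAI. Subpolynomial query complexity for well-conditioned log-concave sampling. Preprint, github.com/openai/math, September 2026.
\bibitem[PW96]{PW} J.~G.~Propp and D.~B.~Wilson. Exact sampling with coupled Markov chains and applications to statistical mechanics. \emph{Random Structures Algorithms}, 1996.
\bibitem[Rd20]{RdA} V.~Roulet and A.~d'Aspremont. Sharpness, restart, and acceleration. \emph{SIAM J.\ Optim.}, 2020.
\bibitem[Tro12]{Tro} J.~A.~Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found.\ Comput.\ Math.}, 2012.
\bibitem[ZAC26]{ZAC} M.~S.~Zhang, J.~M.~Altschuler and S.~Chewi. Algorithmic warm starts for Hamiltonian Monte Carlo. arXiv:2603.22741.
\bibitem[Zhi24]{Zhi} N.~Zhivotovskiy. Dimension-free bounds for sums of independent matrices and simple tensors via the variational principle. \emph{Electron.\ J.\ Probab.}, 2024.
\bibitem[ZS26]{ZS} H.~Zhou and T.~Suzuki. Towards the query complexity of sampling under strong log-concavity and log-Sobolev inequalities. arXiv:2611.05813.
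\end{thebibliography}

\end{document}
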